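\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

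\title[Projective modules and nilpotent groups]{Projective modules over integral group rings of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if $G$ is a finitely generated torsion-free nilpotent group, then every finitely generated projective $\bbZ G$-module of rank at least two is free. This carries the theorem of Quillen, Suslin, and Swan from abelian to nilpotent groups, and by examples of Artamonov the bound on the rank is sharp. More generally, for any finitely generated nilpotent group $G$ and any Dedekind domain $k$, elementary matrices act transitively on unimodular rows of length at least three over $kG$. The method is to fiber the group ring over central subrings until the fibers are simple, and to reassemble the fibers by strong approximation. As an application, we classify certain finite complexes with nilpotent fundamental group up to homotopy.
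\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Serre's problem on projective modules over polynomial rings was solved by Quillen \cite{Qu} and Suslin \cite{Su76}. Swan \cite{Sw} and Suslin \cite{Su77} extended the solution to Laurent polynomials: if $G$ is a free abelian group, then all finitely generated projective $\bbZ G$-modules are free. The same question for other groups is of interest in topology, where stably free $\bbZ G$-modules arise as homotopy groups of finite complexes.

For a non-abelian, finitely generated, torsion-free nilpotent group, Artamonov \cite{Ar81} constructed non-free projective $\bbZ G$-modules of rank one; see also \cite{Le,St85}. What remains of Serre's problem for these groups is to decide whether rank one is the only exception. For arbitrary groups it is not, as Nicholson \cite{Ni} has found non-free stably free modules of any prescribed rank. In the positive direction, the stable range theorems of Stafford and of Brown, Lenagan, and Stafford \cite{St81,BLS} give freeness above a bound that grows with the Hirsch length $h$ of $G$; for instance, rank at least $h+2$ suffices. We know of no earlier bound for $\bbZ G$ that is independent of $G$.

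Freeness in rank at least two is known for some related algebras over fields, such as the Weyl algebras \cite{St78} and quantum polynomial algebras with parameters in general position \cite{Ar94}. The ring $\bbZ G$ differs from these in two respects. All its simple modules are finite, and it has no infinite field of scalars in which to make generic choices.

The goal of this paper is to show that rank one is indeed the only exception. The argument has four parts.
\begin{enumerate}
\item We treat groups with finite commutator subgroup by Suslin's method of monic polynomials (\S~\ref{sec:PI}). One quotient of $G$ of this kind accounts for all irreducible representations of dimension at most $h$, in all characteristics.
\item We introduce a notion of codimension for conditions on vectors in an infinite dimensional space. It drops by at most one under projection along an affine line, and conditions of codimension two can be avoided by integral points (\S~\ref{sec:avoid}).
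\item We estimate the codimension of the non-unimodular pairs over a simple quotient of a group algebra (\S~\ref{sec:simple}).
\item We fiber $\bbZ G$ over $\bbZ$, and then over one central element at a time, until the fibers are simple (\S~\ref{sec:main}). Over a finite field, polynomials in a central element take the place of the missing scalars.
\end{enumerate}
We now state the results.

\subsection{Unimodular rows and projective modules}
A row $(a_1,\dots,a_m)$ over a ring $R$ is unimodular if $\sum a_iR=R$. The group $E_m(R)$ generated by the elementary matrices $e_{ij}(r)$ acts on such rows from the right.

\begin{thm}[Theorem~\ref{thm:main}]\label{thm:A}
Let $G$ be a finitely generated nilpotent group, and let $k$ be a Dedekind domain or a field. For every $m\ge3$, the group $E_m(kG)$ acts transitively on the unimodular rows of length $m$ over $kG$.
\end{thm}

Here $G$ may have torsion. The case we have in mind is $k=\bbZ$, and fields are included because they occur as fibers. For abelian $G$ the theorem is due to Suslin \cite{Su77}.

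\begin{thm}[Corollary~\ref{cor:free}]\label{thm:B}
Let $G$ be a finitely generated nilpotent group.
\begin{enumerate}
\item Every stably free $\bbZ G$-module of rank at least $2$ is free.
\item If $G$ is torsion-free, every finitely generated projective $\bbZ G$-module of rank at least $2$ is free.
\end{enumerate}
\end{thm}

\subsection{Homotopy types of finite complexes}
For $d\ge2$, a $(G,d)$-complex is a finite connected CW-complex of dimension at most $d$, with fundamental group $G$ and $(d-1)$-connected universal cover.

\begin{thm}[Corollary~\ref{cor:top}]\label{thm:C}
Let $G$ be a finitely generated torsion-free nilpotent group of Hirsch length $h\ge1$, and let $d\ge\max(2,h-1)$. Two $(G,d)$-complexes with the same Euler characteristic $\chi$ are homotopy equivalent, provided $(-1)^d\chi\ge2$.
\end{thm}

For example, a finite $2$-complex whose fundamental group is the integral Heisenberg group, and which has $\chi\ge2$, is determined up to homotopy by $\chi$.

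\subsection*{Notations}
Throughout, $G$ is a finitely generated nilpotent group of Hirsch length $h$, and $m\ge3$. Modules are right modules, and stably free modules are finitely generated. The rank of a projective $kG$-module $P$ is that of $P\otimes_{kG}k$. For rows over $R$ we write $a\sim a'$ if $a'\in aE_m(R)$, and we put $\mathbf e=(1,0,\dots,0)$.

We write $\Kdim$ for the Gabriel--Rentschler Krull dimension, with $\Kdim0=-1$, and $\dim R$ for the maximal length of a chain of prime ideals of $R$. The residue field of a point $y$ of a scheme is $\kappa(y)$. For an algebra $R$ over a commutative ring $C$ and a commutative $C$-algebra $L$, we put $R_L=R\otimes_CL$.

\section{Group rings of nilpotent groups}\label{sec:prelim}
In this section, we collect the known results that we use and draw some first consequences.

\subsection{Reminder on rows and group rings}
The following facts about rows are standard \cite{Ba}.
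\begin{enumerate}
\item[\textbf{E}1] If two entries of a row $a$ of length $m\ge3$ form a unimodular pair, then $a\sim\mathbf e$.
\item[\textbf{E}2] Over a semilocal ring, any chosen entry of a unimodular row can be made a unit by adding right multiples of the other entries. This applies to Artinian rings, and to module-finite algebras over commutative local rings.
\item[\textbf{E}3] A diagonal matrix with entries $g,g^{-1},1,\dots,1$, in any order, lies in $E_m$.
\end{enumerate}
We also use the following facts about $G$. Here $C$ is a commutative Noetherian ring and $K$ is a field.
\begin{enumerate}
\item[\textbf{G}1] The ring $CG$ is Noetherian, and $\dim KG\le\Kdim KG=h$ \cite[Chapters 1 and 6]{MR}.
\item[\textbf{G}2] (Generic freeness.) If $C$ is a domain and $N$ is a finitely generated $CG$-module, then $N[c^{-1}]$ is free over $C[c^{-1}]$ for some $0\ne c\in C$ \cite{Ha}, \cite[\S~9.4]{MR}.
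\item[\textbf{G}3] In any quotient ring of $KG$, every non-zero ideal contains a non-zero central element \cite{Ro}, \cite[\S~11.3]{Pa}.
\item[\textbf{G}4] If $K$ is finite, then every simple $KG$-module, and hence every simple quotient ring of $KG$, is finite \cite{Ha}.
\item[\textbf{G}5] Every finite dimensional irreducible representation of $G$ over an algebraically closed field is monomial \cite[Chapter 1]{We}.
\end{enumerate}

\subsection{Fibers over central subrings}

\begin{lemma}\label{lem:schur}
Let $R$ be an algebra over a commutative ring $C$, and let $N\ne0$ be a finitely generated $R$-module. Then $N\otimes_C\kappa(\fp)\ne0$ for some $\fp\in\Spec C$.
\end{lemma}
\begin{proof}
On a simple quotient of $N$, each element of $C$ acts as zero or bijectively. This quotient is therefore a vector space over some $\kappa(\fp)$.
\end{proof}

\begin{lemma}\label{lem:cases}
Let $R\ne0$ be a quotient ring of $KG$. At least one of the following holds.
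\begin{enumerate}
\item $R$ has a non-zero nilpotent ideal.
\item $R$ is a product of two non-zero rings.
\item $R$ has a central element $z$ that is transcendental over $K$.
\item $R$ is simple, and its center is algebraic over $K$.
\end{enumerate}
In case (3), the ring $R\otimes_{K[z]}K(z)$ is non-zero and has dimension less than $\dim R$.
\end{lemma}
\begin{proof}
Suppose (1)--(3) fail. For any central $z$, the algebra $K[z]$ is finite dimensional, reduced, and without non-trivial idempotents, so it is a field. Hence the center is a field, and $R$ is simple by \textbf{G}3.

In case (3), the localization is non-zero, and its primes are the primes $P$ of $R$ with $P\cap K[z]=0$. It suffices to show that no such $P$ is maximal. If it were, $R/P$ would be a non-zero vector space over $K(z)$. It would then not be free over any $K[z][c^{-1}]$, contrary to \textbf{G}2.
\end{proof}

\subsection{Representations of small dimension}

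\begin{lemma}\label{lem:H}
There is a normal subgroup $H$ of $G$ such that $G/H$ has finite commutator subgroup, and $H$ acts trivially in every irreducible representation of $G$ of dimension at most $h$ over any algebraically closed field.
\end{lemma}
\begin{proof}
Let $G_1$ be generated by the elements $g^{h!}$, $g\in G$, and put $H=[G_1,G_1]$. By \textbf{G}5, in each of the representations in question $G_1$ acts by diagonal matrices in a suitable basis, so $H$ acts trivially.

The group $G/G_1$ is finitely generated, nilpotent, and of finite exponent, hence finite. So $G/H$ is virtually abelian. Its quotient by its finite torsion subgroup is torsion-free nilpotent and virtually abelian. Since roots are unique in torsion-free nilpotent groups, this quotient is abelian.
\end{proof}

\section{Groups with finite commutator subgroup}\label{sec:PI}
In this section, we prove Theorem~\ref{thm:A} when the commutator subgroup is finite. We follow the method of Suslin \cite{Su77}. Artamonov has developed this method for certain crossed products, including quantum polynomials at roots of unity \cite{Ar95a,Ar95b}. We give the details in the form that we need.

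\subsection{A local-global principle}
The next lemma combines the patching argument of Quillen and Suslin with the homotopy trick of Swan and Weibel (see \cite{La}).

\begin{lemma}\label{lem:patch}
Let $A=\bigoplus_{j\ge0}A_j$ be a graded algebra over a commutative domain $C$ placed in degree $0$, and assume $A$ is torsion-free over $C$. Let $a\in A^m$, with degree $0$ part $a^{(0)}$. If $a\sim\mathbf e$ over $A_\fm$ for every maximal ideal $\fm$ of $C$, then $a\sim a^{(0)}$ over $A$.
\end{lemma}
\begin{proof}
Let $w(s)$ be the image of $a$ under the homomorphism $A\to A[s]$ that multiplies $A_j$ by $s^j$. Put
\[
\fq=\{c\in C\mid w(s+cs')\sim w(s)\text{ over }A[s,s']\}.
\]
Substituting for $s$ and $s'$ shows that $\fq$ is an ideal. If $1\in\fq$, setting $s=0$ and $s'=1$ proves the lemma. So it suffices to show that $\fq\not\subseteq\fm$ for each $\fm$.

By assumption, $w(s)=\mathbf e\,g(s)$ with $g(s)\in E_m(A[c^{-1}][s])$ for some $c\in C\setminus\fm$. Let $E(N)$ be the group generated by the matrices $e_{ij}(c^N\beta)$, $\beta\in A[s,s']$. We claim that for any $\gamma\in E_m(A[c^{-1}][s])$ and any $N$, we have $\gamma^{-1}E(N')\gamma\subseteq E(N)$ for all large $N'$. We may assume $\gamma=e_{pq}(\alpha)$. For generators $e_{ij}$ with $(i,j)\ne(q,p)$, the claim follows from the commutator relations. The remaining generators reduce to these by the identity
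\[
e_{qp}(c^{2M}\beta)=[e_{ql}(c^M\beta),e_{lp}(c^M)],\qquad l\ne p,q.
\]

Now write $g(s)=\prod_\nu e_{i_\nu j_\nu}(\alpha_\nu(s))$, and let $\gamma_\nu$ be the product of the factors after the $\nu$-th. Then
\[
g(s)^{-1}g(s+c^Ns')=\prod_\nu\gamma_\nu^{-1}\,e_{i_\nu j_\nu}\big(\alpha_\nu(s+c^Ns')-\alpha_\nu(s)\big)\,\gamma_\nu .
\]
By the claim, this lies in $E(0)$ for large $N$. Hence $c^N\in\fq$.
\end{proof}

\subsection{Transitivity}

\begin{prop}\label{prop:PI}
Let $\Gamma$ be a finitely generated group with finite commutator subgroup, and let $k$ be a Dedekind domain or a field. Then $a\sim\mathbf e$ for every unimodular row $a$ of length $m\ge3$ over $A=k\Gamma$.
\end{prop}
\begin{proof}
There is a finite normal subgroup $F$ with $\Gamma/F\cong\bbZ^n$. Conjugacy classes in $\Gamma$ are finite, so the center has finite index. Choose a central subgroup $\Lambda\cong\bbZ^n$ of finite index. Then $A$ is a free module of finite rank over $Z=k\Lambda=k[t_1^{\pm1},\dots,t_n^{\pm1}]$.

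\emph{Step 1.} Apply \textbf{E}2 to make $a_1$ a unit modulo some maximal ideal of $Z$. The support of $A/a_1A$ is then a proper closed subset of $\Spec Z$. Choose a closed point on each of its components, and apply \textbf{E}2 to make $a_2$ a unit modulo all these points. The annihilator $\fa\subseteq Z$ of $A/(a_1A+a_2A)$ now has height at least $2$. If $\fa=Z$ we are done by \textbf{E}1. Otherwise $n\ge1$.

\emph{Step 2.} For a commutative Noetherian ring $B$, the leading coefficients of an ideal of $B[t]$ form an ideal of $B$ of at least the same height \cite[\S~III.3]{La}. Apply this $n$ times to $\fa\cap k[t_1,\dots,t_n]$. As $\dim k\le1$, we find $f_+\in\fa$ whose lexicographically highest coefficient is $1$. Using the variables $t_i^{-1}$, we find $f_-\in\fa$ whose lowest coefficient is $1$.

Choose a non-zero homomorphism $\Lambda\to\bbZ$ that orders the monomials of $f_+$, and those of $f_-$, lexicographically. A positive rational multiple of it extends to a surjection $\chi:\Gamma\to\bbZ$, which defines a grading $A=\bigoplus_{j\in\bbZ}A_j$. Fix $t\in\Lambda$ with $\chi(t)>0$.

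Since $\fa\subseteq a_1A+a_2A$, we may add $f_+t^N+f_-t^{-N}$ to $a_3$. For large $N$, the highest and the lowest homogeneous components of the new $a_3$ are elements of $\Gamma$. By \textbf{E}3 we may assume the lowest one is $1$. For $i\ne3$ we have $a_i\equiv(1-a_3)^Na_i$ modulo $a_3A$, so we may also assume $a_i\in A_{>0}$.

Now $a$ is a row over $A^+=A_{\ge0}$, and $a^{(0)}=(0,0,1,0,\dots,0)$. It is unimodular over $A^+$, because $\sum a_iA^+$ contains $A_{\ge N}$ for large $N$, and $a_3$ is a unit modulo $A_{\ge N}$.

\emph{Step 3.} Let $C=k[\Lambda\cap\ker\chi]$. Each $A_j$ is finite over $C$, and $A^+$ is finite over $C[t]$. The highest component of $a_3$ lies in $\Gamma$, so $A^+/a_3A^+$ is finite over $C$. Therefore $a_3A^+$ contains a monic polynomial $\phi\in C[t]$.

For a maximal ideal $\fm$ of $C$, the ring $A^+_\fm/(\phi)$ is finite over $C_\fm$. By \textbf{E}2, elementary operations over $A^+_\fm$ make $a_1$ a unit modulo $\phi$, and then $(a_1,a_3)$ is unimodular. So $a\sim\mathbf e$ over $A^+_\fm$. Lemma~\ref{lem:patch} gives $a\sim a^{(0)}\sim\mathbf e$.
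\end{proof}

\section{Avoidable conditions}\label{sec:avoid}
In this section, we set up the general position arguments. Unimodularity is not an open condition on the coefficients of a row, so enlarging a family of rows can destroy the fact that its general member is unimodular. The definitions below are designed to deal with this.

\subsection{Conditions and families}
Let $C$ be a commutative Noetherian ring and $V$ a $C$-module, not necessarily finitely generated. A \emph{family} is an element $f\in V[x]$, where $x=(x_1,\dots,x_n)$ and $n\ge0$. An \emph{extension} of $f$ is a family $F\in V[x,y]$ in finitely many more variables with $F(x,0)=f(x)$.

\begin{definition}
A \emph{condition} $\fB$ on $V$ over $C$ specifies, for every field $L$ over $C$, a set of \emph{bad} vectors in $V\otimes_CL$, subject to two requirements.
\begin{enumerate}
\item For any field extension $L\subseteq L'$, a vector is bad over $L$ if and only if it is bad over $L'$.
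\item For every family $f$, the \emph{bad locus} $\fB(f)=\{y\in\bbA^n_C\mid f(y)\text{ is bad}\}$ is constructible.
\end{enumerate}
Vectors that are not bad are called \emph{good}.
\end{definition}

For a Noetherian $C$-algebra $C'$ we obtain a condition $\fB_{C'}$ on $V\otimes_CC'$. Requirement (2) persists, since every family over $C'$ is pulled back from a linear family $\sum y_iv_i$ over $C$.

A subset of $\bbA^n_K$ has \emph{codimension at least $c$} if the residue field of each of its points has transcendence degree at most $n-c$ over $K$. For a constructible set, this is the usual condition on its closure.

\begin{definition}
A condition over a field is \emph{$c$-avoidable} if every family has an extension whose bad locus has codimension at least $c$.
\end{definition}

\begin{remark}\label{rmk:basic}
We use three simple observations.
\begin{enumerate}
\item The pull-back of a $c$-avoidable condition along a linear surjection is $c$-avoidable. Indeed, one extends the image of a family and lifts the new terms.
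\item Let $C$ be a domain with fraction field $K$, and let $f\in V[x]$. Any extension of $f$ over $K$ comes from an extension over $C$, once the new variables are multiplied by a suitable non-zero element of $C$.
\item Let $C$ be a Dedekind domain. If the generic fiber of a constructible subset of $\bbA^n_C$ is empty, or has codimension at least $c$, then the same holds for all but finitely many closed fibers.
\end{enumerate}
\end{remark}

\subsection{Push-forward along an affine line}
Let $\fB$ be a condition on $V$ over $C[z]$. We define a condition $\pi_*\fB$ on $V$ over $C$ by declaring a vector of $V\otimes_CL=V\otimes_{C[z]}L[z]$ to be bad if it is bad at some point of $\Spec L[z]$. The locus $(\pi_*\fB)(f)$ is the image of $\fB(f)$ under the projection $\b\bbA^n_{C[z]}\to\bbA^n_C$, so it is constructible by Chevalley's theorem. This construction commutes with base change in $C$.

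\begin{prop}\label{prop:push}
Let $K$ be a field and $\fB$ a condition over $K[z]$. Assume that $\fB_{K(z)}$ is $(c+1)$-avoidable, and that $\fB_{\kappa(s)}$ is $c$-avoidable for every closed point $s$. Then $\pi_*\fB$ is $c$-avoidable.
\end{prop}
\begin{proof}
Let $f\in V[x]$. We introduce three blocks of new variables $y_1,y_2,y_3$, and terms $g_1,g_2,g_3$ with coefficients in $V$, such that $g_i$ vanishes at $y_i=0$.

By Remark~\ref{rmk:basic}, we can choose $g_1(x,y_1)$ so that the fibers of $\fB(f+g_1)$ have codimension at least $c+1$ away from a finite set $S_1$ of closed points. By the assumption on closed points and the Chinese remainder theorem, we can choose $g_2(x,y_2)$ so that the fibers of $\fB(f+g_2)$ over $S_1$ have codimension at least $c$. Finally, choose $g_3(x,y_1,y_2,y_3)$ so that, for $F=f+g_1+g_2+g_3$, the fibers of $\fB(F)$ have codimension at least $c+1$ away from a finite set $S_2\supseteq S_1$ of closed points.

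Let $\delta_1,\delta_2\in K[z]$ vanish exactly on $S_1$ and on $S_2\setminus S_1$, respectively. Put
\[
F'=F(x,\ \delta_1y_1,\ \delta_2y_2,\ \delta_1\delta_2y_3).
\]
This is an extension of $f$, say in $N$ variables altogether. Up to rescaling and unused variables, it equals $f+g_2$ over $S_1$, it equals $f+g_1$ over $S_2\setminus S_1$, and it equals $F$ elsewhere. So finitely many closed fibers of $\fB(F')$ have dimension at most $N-c$, and all other fibers have dimension at most $N-c-1$. Hence $\fB(F')$ and its image in $\bbA^N_K$ have dimension at most $N-c$.
\end{proof}

\begin{corollary}\label{cor:push}
Let $\fB$ be a condition over $K[z_1,\dots,z_r]$. Assume $\fB_L$ is $c$-avoidable for all $c$ and all fields $L$ over this ring. Then the push-forward of $\fB$ to $K$ is $c$-avoidable for all $c$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:push} and base change, the push-forward to $K[z_1,\dots,z_{r-1}]$ satisfies the same assumption. Now use induction on $r$.
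\end{proof}

\subsection{Integral points}
The complement of a subvariety of codimension two in an affine space satisfies strong approximation; see, e.g., \cite{CX}. The following is a version of that fact for conditions.

\begin{prop}\label{prop:sieve}
Let $C$ be a Dedekind domain that is not a field, with fraction field $K$, and let $\fB$ be a condition on $V$ over $C$. Assume that $\fB_K$ is $2$-avoidable, and that $V/\fp V$ contains a good vector for every maximal ideal $\fp$. Then some $v\in V$ is good at every point of $\Spec C$.
\end{prop}
\begin{proof}
Every congruence class in $C^N$ modulo a non-zero ideal is Zariski dense in $\bbA^N_K$. So by Remark~\ref{rmk:basic}(2), there is $v^0\in V$ that is good at the generic point. It is bad at only finitely many closed points, and by the Chinese remainder theorem there is $v^1\in V$ that is good at all of those.

Let $F$ be an extension over $C$ of the family $x_0v^0+x_1v^1$, in $N$ variables altogether, such that the closure $Y\subseteq\bbA^N_K$ of the generic fiber of $\fB(F)$ has codimension at least $2$. Both $v^0$ and $v^1$ are values of $F$. Hence, for \emph{every} maximal ideal $\fp$, some point of $(C/\fp)^N$ lies outside $\fB(F)$.

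Choose $y^0\in C^N$ outside $Y$, and let $S$ be the finite set of closed points at which $F(y^0)$ is bad. The cone over $Y$ with vertex $y^0$ has dimension less than $N$. We may therefore choose $y^1\in C^N$ outside its closure such that $F(y^1)$ is good at all points of $S$.

The line through $y^0$ and $y^1$ misses $Y$. So the bad locus of the one-variable family $F(y^0+t(y^1-y^0))$ lies over a finite set $S'$ of closed points. Choose $\tau\in C$ congruent to $1$ at the points of $S$ and to $0$ at the points of $S'\setminus S$. Then $v=F(y^0+\tau(y^1-y^0))$ is good everywhere.
\end{proof}

\subsection{The unimodularity condition}\label{subsec:unimod}
Let $R$ be a quotient ring of $CG$, let $J$ be a two-sided ideal of $R$, and let $(a_1,\dots,a_m)$ be a unimodular row over $R$. Put $V=J^{m-1}\oplus J^{m-2}$, where the exponents denote direct sums. To $v=(u_2,\dots,u_m;u_3',\dots,u_m')$ we attach
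\begin{equation}\label{eq:b}
b_1=a_1+\sum_{i\ge2}a_iu_i,\qquad b_2=a_2+\sum_{i\ge3}a_iu_i'.
\end{equation}
Note that
\[
(a_1,\dots,a_m)\sim(b_1,a_2,\dots,a_m)\sim(b_1,b_2,a_3,\dots,a_m).
\]
Call $v\in V\otimes_CL$ bad if the pair $(b_1,b_2)$ is not unimodular over $R_L$.

This defines a condition, which we denote by $\fB_{R/C}$. Indeed, for a family over $C[x]$, the bad locus is the set of points at which the finitely generated $C[x]G$-module $R[x]/(b_1R[x]+b_2R[x])$ has non-zero fiber. This set is constructible by \textbf{G}2, applied to the quotients of $C[x]$ by prime ideals.

\begin{remark}\label{rmk:base}
Let $C=K$ be a field. Lemma~\ref{lem:schur} has two consequences.
\begin{enumerate}
\item If $R$ is made a $K[z]$-algebra by means of a central element, then $\fB_{R/K}=\pi_*\fB_{R/K[z]}$.
\item If $R$ is an algebra over an algebraic extension $K'$ of $K$, then $\fB_{R/K}(f)$ is the image of $\fB_{R/K'}(f)$. So $\fB_{R/K}$ is $c$-avoidable if and only if $\fB_{R/K'}$ is.
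\end{enumerate}
\end{remark}

\section{The simple fibers}\label{sec:simple}
In this section, we show that $\fB_{R/K}$ is highly avoidable when $R$ is a simple quotient of $KG$ of large or infinite dimension.

\subsection{Finite dimensional algebras}

\begin{prop}\label{prop:fd}
In the setting of \S~\ref{subsec:unimod}, let $R$ be central simple of dimension $e^2$ over a field $K$, and let $J=R$. Then $\fB_{R/K}$ is $(e+1)$-avoidable.
\end{prop}
\begin{proof}
We extend a family by adding $\sum y_jv_j$, where $(v_j)$ is a basis of $V$. It then suffices to show that the bad vectors have codimension at least $e+1$ in $V$. For this we may assume that $K$ is algebraically closed and $R=\operatorname{End}(U)$, with $\dim U=e$.

Let $U'=\sum_{i\ge3}a_iU$, of dimension $\rho$, and fix $u_2$. As the other coordinates vary, $(b_1,b_2):U^2\to U$ runs through all lifts of a fixed surjection $U^2\to U/U'$. Let $U''$ be the kernel of this surjection, so $\dim U''=e+\rho$. The pair is unimodular if and only if the restriction $U''\to U'$ is onto. This restriction depends on the coordinates through a surjective affine-linear map to $\Hom(U'',U')$. In that space the non-surjective maps have codimension $e+1$, or do not exist if $\rho=0$.
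\end{proof}

\subsection{Generators of torsion modules}
We need the fact that torsion modules over our simple fibers are cyclic, in a strong sense. For Weyl algebras this was conjectured in \cite[Conjecture 3.8]{St78}, and has recently been proved by Albert, Moser, and Philipp \cite{AMP}. For us it is an auxiliary result, and we include a proof that covers the rings at hand.

For $\gamma\ge0$ and a Noetherian module $N$ with $\Kdim N\le\gamma$, let $\ell_\gamma(N)$ be the length of $N$ in the quotient category by the modules of Krull dimension less than $\gamma$. It is finite and additive in exact sequences, and it vanishes if and only if $\Kdim N<\gamma$ \cite[\S~6.2]{MR}. The following lemma is a form of Flanders' observation on linear spaces of matrices \cite{Fl}.

\begin{lemma}\label{lem:pencil}
Let $R$ be a Noetherian algebra over a field $K$. Let $f_0,f_1,f_2:X\to Y$ be maps of finitely generated $R$-modules, with $\Kdim Y\le\gamma$. For all but finitely many $\tau\in K$,
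\[
\ell_\gamma\big(\coker(f_0+\tau f_1+\tau^2f_2)\big)\le\ell_\gamma\big(Y/(f_0X+f_1(\ker f_0))\big).
\]
\end{lemma}
\begin{proof}
Let $N$ be the cokernel of $f_0+tf_1+t^2f_2:X[t]\to Y[t]$, and let $N'$ be its quotient by the $K[t]$-torsion. As $R[t]$ is Noetherian, one non-zero polynomial kills the torsion. Away from its roots, the cokernel in the statement is $N'/(t-\tau)N'$.

Let $F_j\subseteq N'$ be the image of $Y+Yt+\dots+Yt^j$. For any $\tau$, the modules $F_j/(t-\tau)F_{j-1}$ are successive quotients of $Y$, with direct limit $N'/(t-\tau)N'$. They stabilize because $Y$ is Noetherian. Since $t-\tau$ is injective on $N'$, we get
\[
\ell_\gamma(N'/(t-\tau)N')=\ell_\gamma(F_j)-\ell_\gamma(F_{j-1})\quad\text{for large }j.
\]
Thus the left side is independent of $\tau$.

It remains to bound it for $\tau=0$. The module $N'/tN'$ is a quotient of $Y/f_0X$. If $f_0\xi=0$, then $f_1\xi+tf_2\xi$ is killed by $t$ in $N$, so $f_1\xi$ vanishes in $N'/tN'$.
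\end{proof}

Recall that a module over a simple Noetherian ring $R$ is \emph{torsion} if the annihilator of each element is an essential right ideal. An example is $R/bR$ for a regular element $b$.

\begin{lemma}\label{lem:cyclic}
Let $R$ be a simple Noetherian algebra of finite Krull dimension over an infinite field $K$. Let $M$ be a finitely generated torsion module. For every essential right ideal $\fr$ there is $\mu\in M$ with $\mu\fr=M$.
\end{lemma}
\begin{proof}
Let $(P_\gamma)$ be the statement that for every essential $\fr$ there is $\mu$ with $\Kdim(M/\mu\fr)\le\gamma$. It holds for $\gamma=\Kdim M$, and we want $(P_{-1})$. Assume $(P_\gamma)$ with $\gamma\ge0$. We deduce $(P_{\gamma-1})$.

Fix $\fr$. Among the $\mu$ provided by $(P_\gamma)$, choose one for which $\ell=\ell_\gamma(M/\mu\fr)$ is minimal, and suppose $\ell>0$. The right ideal $\fs=\fr\cap\ann\mu$ is essential. As $R$ is simple, $M$ is the sum of the submodules $\mu'\fs$, $\mu'\in M$. So for some $\mu'$ we have
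\[
\ell_\gamma\big(M/(\mu\fr+\mu'\fs)\big)<\ell.
\]
Apply $(P_\gamma)$ to the essential right ideal $\ft=\fs\cap\ann\mu'$. This gives $\mu''$ such that $Y=M/\mu''\ft$ has Krull dimension at most $\gamma$.

For $0\ne\tau\in K$, put $\mu_\tau=\mu+\tau\mu'+\tau^2\mu''$. Then $\mu_\tau\fr\supseteq\mu_\tau\ft=\mu''\ft$. Hence $M/\mu_\tau\fr$ is the cokernel of the map $\fr\to Y$ given by $\mu_\tau$, and it has Krull dimension at most $\gamma$. Since $\mu\fs=0$, Lemma~\ref{lem:pencil} gives $\ell_\gamma(M/\mu_\tau\fr)<\ell$ for all but finitely many $\tau$. This contradicts the choice of $\mu$.
\end{proof}

\subsection{Infinite dimensional algebras}
For the rest of this section, $R$ is an infinite dimensional simple quotient of $KG$ with center $K$. Then $K$ is infinite by \textbf{G}4. For every field extension $L$ of $K$, the ring $R_L$ is simple, Noetherian, and of finite Krull dimension. By Goldie's theorem, an element of $R_L$ that is not regular has non-zero annihilators on both sides.

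\begin{lemma}\label{lem:W}
For every $c$ there is a finite dimensional subspace $W\subseteq R$ such that $\dim_L(l\,W_L\,r)\ge c$ for all field extensions $L$ of $K$ and all non-zero $l,r\in R_L$.
\end{lemma}
\begin{proof}
Enlarging $W$ preserves the property, and enlarging $L$ does not change the dimension. So we may assume $K$ is algebraically closed. The Goldie quotient ring of $R$ is a matrix ring $M_e(\Delta)$ over an infinite dimensional division algebra $\Delta$. The ring $\Delta_L$ is a domain: a relation $\alpha\beta=0$ with $\alpha,\beta\ne0$ would be defined over a finitely generated subalgebra of $L$, and could be specialized at a $K$-point where neither factor vanishes.

Choose a $c$-dimensional subspace $W_1\subseteq\Delta$, and a regular $s\in R$ such that $W=M_e(W_1)s$ lies in $R$. Given $l$ and $r$, pick non-zero entries $l_{pi}$ and $(sr)_{jq}$ of the matrices $l,sr\in M_e(\Delta_L)$. For $w\in W_1\otimes L$, let $w_{ij}$ be the matrix with entry $w$ in position $(i,j)$ and zeros elsewhere. The $(p,q)$-entry of $l\,w_{ij}s\,r$ is $l_{pi}w(sr)_{jq}$, which is non-zero whenever $w\ne0$.
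\end{proof}

\begin{lemma}\label{lem:regular}
In the setting of \S~\ref{subsec:unimod}, let $J=R$. For every $c$, every family has an extension for which the set of points where $b_1$ is not regular is constructible of codimension at least $c$.
\end{lemma}
\begin{proof}
This set is constructible for any family. Indeed, let $B$ be the quotient of $K[x]$ by a prime ideal. By \textbf{G}2, after inverting a non-zero element of $B$, the kernel and the cokernel of left multiplication by $b_1$ on $R_B$ are free over $B$. The kernel then commutes with base change.

Let $(w_j)$ be a basis of the space $W$ of Lemma~\ref{lem:W}. Extend the given family by adding $\sum_jy_{ij}w_j$ to $u_i$ for each $i\ge2$, and let $N$ be the total number of variables. Suppose $b_1$ is not regular at a point whose residue field $L$ has transcendence degree greater than $N-c$. Choose non-zero $l,r\in R_L$ with $lb_1=0=b_1r$. Since $(b_1,a_2,\dots,a_m)$ is unimodular, $la_i\ne0$ for some $i\ge2$.

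A $K$-derivation of $L$ is determined by its values on the $N$ coordinates. In this way the derivations form a subspace of $L^N$. In any characteristic its dimension is at least the transcendence degree, so it exceeds $N-c$. By Lemma~\ref{lem:W}, there is a $c$-dimensional space of vectors $\theta\in L^N$, supported on the coordinates $y_{ij}$ with the chosen $i$, on which the map
\[
\theta\longmapsto la_i\Big(\sum_j\theta_{ij}w_j\Big)r
\]
is injective. The two subspaces meet in a non-zero derivation $\partial$. Extend $\partial$ to $R_L$ so that it vanishes on $R$. Then
\[
0=l\,\partial(b_1r)=l(\partial b_1)r+lb_1(\partial r)=la_i\Big(\sum_j\partial(y_{ij})w_j\Big)r\ne0,
\]
which is a contradiction.
\end{proof}

\begin{prop}\label{prop:inf}
With $R$ as above and $J=R$, the condition $\fB_{R/K}$ is $c$-avoidable for every $c$.
\end{prop}
\begin{proof}
Consider a family, with associated pair $(b_1(x),b_2(x))$. By Lemma~\ref{lem:regular}, we may assume that $b_1$ is regular outside a constructible set $Y\subseteq\bbA^n_K$ of codimension at least $c$. From now on we only change the coordinates $u_i'$.

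Define a condition $\fB'$ on $R[x]^{m-2}$ over $K[x]$ as follows. At a field-valued point of $\bbA^n_K$, a vector $(u_3',\dots,u_m')$ is bad if the point lies outside $Y$ and the pair $(b_1,\ b_2+\sum_{i\ge3}a_iu_i')$ is not unimodular.

We claim that $\fB'_L$ is $c'$-avoidable for all $c'$ and all fields $L$ over $K[x]$. This is trivial for points in $Y$. Otherwise $M=R_L/b_1R_L$ is a torsion module. Let $M'\subseteq M$ be generated by the images of $a_3,\dots,a_m$. A family for $\fB'_L$ in variables $y$ determines an element $\beta(y)\in M[y]$, namely the image of the second entry of the pair. Let $\fr$ be the common annihilator of the coefficients of $\beta$, an essential right ideal. Lemma~\ref{lem:cyclic}, applied to $(M')^{c'}$, gives $\mu_1,\dots,\mu_{c'}\in M'$ with
\[
(\mu_1,\dots,\mu_{c'})\,\fr=(M')^{c'}.
\]
Lift the $\mu_j$ to $\sum_{i\ge3}a_iR_L$, and extend the family so that $\beta(y)$ becomes $\beta(y)+\sum t_j\mu_j$.

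Consider a point with values in a field $L'$ at which some $t_j\ne0$. There
\[
\Big(\beta(y)+\sum t_j\mu_j\Big)(\fr\otimes_LL')=M'\otimes_LL'.
\]
So the submodule generated by this element contains $M'\otimes_LL'$, and hence also the image of $a_2$. It is therefore all of $M\otimes_LL'$. Thus the bad locus lies in $\{t_1=\dots=t_{c'}=0\}$, which proves the claim.

By Corollary~\ref{cor:push}, the push-forward of $\fB'$ to $K$ is $c$-avoidable. Extending the zero family, we obtain $F\in R[x,y]^{m-2}$ with $F(x,0)=0$, such that the projection of $\fB'(F)$ to the space of $y$ has codimension at least $c$. Then $\fB'(F)$ itself has codimension at least $c$. Add $F$ to the coordinates $u_i'$ of the original family. The result is an extension whose bad locus lies in the union of $\fB'(F)$ and the preimage of $Y$.
\end{proof}

\section{Unimodular rows over the group ring}\label{sec:main}
In this section, we prove Theorem~\ref{thm:A}. Let $k$ be a Dedekind domain or a field. Let $H$ be as in Lemma~\ref{lem:H}, and let $I$ be the kernel of $kG\to k[G/H]$. We fix a unimodular row $a$ of length $m$ over $kG$ with
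\begin{equation}\label{eq:cong}
a\equiv\mathbf e\pmod I.
\end{equation}

Let $C$ be a commutative Noetherian $k$-algebra and $R$ a quotient of $CG$. We form $V=V_R$ and $\fB_{R/C}$ as in \S~\ref{subsec:unimod}, using the image of $a$ and the ideal $J$ generated by the image of $I$. For a field $L$ over $C$, the condition $(\fB_{R/C})_L$ is the pull-back of $\fB_{R_L/L}$ along the surjection $V_R\otimes_CL\to V_{R_L}$. So avoidability and the existence of a good vector both pass from the latter condition to the former.

\subsection{Codimension over a field}

\begin{prop}\label{prop:codim}
Let $K$ be a field over $k$, let $0\le d\le h$, and let $R$ be a quotient of $KG$ with $\dim R\le d$. Then $\fB_{R/K}$ is $(h+2-d)$-avoidable. In particular, it is $2$-avoidable for every quotient $R$ of $KG$.
\end{prop}
\begin{proof}
Put $c=h+2-d$. We use induction on $d$, for all fields at once. For fixed $d$ and $K$ we use Noetherian induction, so we may assume that $R\ne0$ and that the statement holds for all proper quotients of $R$. We go through the cases of Lemma~\ref{lem:cases}.

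In case (1), the condition is pulled back from a proper quotient, since nilpotent ideals do not affect unimodularity.

In case (2), we have $R=R_1\times R_2$ and $V_R=V_{R_1}\oplus V_{R_2}$. We extend the two components of a family separately. The resulting bad locus is the union of two sets of codimension at least $c$.

In case (3), we have $d\ge1$, and we view $R$ as a $K[z]$-algebra. Its generic fiber is a quotient of $K(z)G$ of dimension at most $d-1$, so its condition is $(c+1)$-avoidable. Each closed fiber is a proper quotient of $R$. Its condition is thus $c$-avoidable over $K$, and hence over the residue field by Remark~\ref{rmk:base}(2). Now apply Proposition~\ref{prop:push} and Remark~\ref{rmk:base}(1).

In case (4), we may replace $K$ by the center of $R$, by Remark~\ref{rmk:base}(2). If $J=0$, then no vector is bad, by \eqref{eq:cong}. Otherwise $J=R$. If $R$ is infinite dimensional, we apply Proposition~\ref{prop:inf}. If $\dim_KR=e^2$, then $R_{\overline K}\cong M_e(\overline K)$ gives an irreducible representation of $G$ in which $H$ acts non-trivially. So $e\ge h+1$ by Lemma~\ref{lem:H}, and the condition is $(h+2)$-avoidable by Proposition~\ref{prop:fd}.
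\end{proof}

\subsection{Rational points}

\begin{prop}\label{prop:point}
Let $K$ be a field over $k$, and let $R$ be a quotient of $KG$. Then $V_R$ contains a good vector.
\end{prop}
\begin{proof}
If $K$ is infinite, take a family whose bad locus is not dense, and evaluate it at a $K$-point outside that locus.

Let $K$ be finite. We use Noetherian induction and Lemma~\ref{lem:cases}. Cases (1) and (2) reduce at once to proper quotients. In case (4), the ring $R$ is finite by \textbf{G}4. If $J=0$ then $0$ is good, and if $J=R$ then \textbf{E}2 allows us to make $b_1$ a unit.

In case (3), consider $\fB_{R/K[z]}$. Its generic fiber is $2$-avoidable by Proposition~\ref{prop:codim}. The closed fibers of $R$ are proper quotients, so they have good vectors by induction. Proposition~\ref{prop:sieve} gives a vector that is good at all points of $\Spec K[z]$. By Lemma~\ref{lem:schur}, its pair $(b_1,b_2)$ is unimodular over $R$.
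\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
Let $k$ be a Dedekind domain or a field, and let $G$ be a finitely generated nilpotent group. Every unimodular row $a$ of length $m\ge3$ over $kG$ satisfies $a\sim\mathbf e$.
\end{theorem}
\begin{proof}
Apply Proposition~\ref{prop:PI} to $\Gamma=G/H$. Since elementary matrices lift along $kG\to k\Gamma$, we may assume \eqref{eq:cong}.

By \textbf{E}1, it suffices to find $v\in V_{kG}$ for which the pair \eqref{eq:b} is unimodular. If $k$ is a field, this is Proposition~\ref{prop:point}. Otherwise, $\fB_{kG/k}$ satisfies the assumptions of Proposition~\ref{prop:sieve}: at the generic point by Proposition~\ref{prop:codim}, and at the closed points by Proposition~\ref{prop:point}. So some $v$ is good at every point of $\Spec k$, and its pair is unimodular by Lemma~\ref{lem:schur}.
\end{proof}

\section{Applications}\label{sec:app}
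In this section, we deduce Theorems~\ref{thm:B} and~\ref{thm:C}.

\subsection{Projective modules}

\begin{corollary}\label{cor:free}
Let $k$ and $G$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Every stably free $kG$-module of rank at least $2$ is free.
\item If $k$ is a principal ideal domain and $G$ is torsion-free, then every finitely generated projective $kG$-module of rank at least $2$ is free.
\item The map $\GL_2(kG)\to K_1(kG)$ is surjective.
\end{enumerate}
\end{corollary}
\begin{proof}
Write $R=kG$. If $P\oplus R\cong R^m$ with $m\ge3$, then $P$ is the kernel of a map $R^m\to R$ given by a unimodular row. By Theorem~\ref{thm:main}, $P\cong R^{m-1}$. Cancelling one free summand at a time gives (1).

In (2), the ring $R$ is an iterated skew Laurent extension of $k$. All finitely generated projective $R$-modules are therefore stably free \cite[\S~12.3]{MR}, and (1) applies.

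For (3), let $g\in\GL_m(R)$ with $m\ge3$. Elementary column operations turn its last row into $(0,\dots,0,1)$, and elementary row operations then clear the rest of the last column. Now use induction on $m$.
\end{proof}

\subsection{Finite complexes}

\begin{corollary}\label{cor:top}
Let $G$ be torsion-free with $h\ge1$, and let $d\ge\max(2,h-1)$. Let $X$ be a $(G,d)$-complex with $r=(-1)^d\chi(X)\ge2$. Then $\pi_d(X)\cong(\bbZ G)^r$, and the homotopy type of $X$ depends only on $G$, $d$, and $r$.
\end{corollary}
\begin{proof}
The group $G$ is the fundamental group of a closed, orientable, aspherical $h$-dimensional nilmanifold, whose Euler characteristic is zero. So $\bbZ$ has a finite free resolution of length $h\le d+1$ over $\bbZ G$. Compare it with the exact sequence
\[
0\to\pi_d(X)\to C_d(\widetilde X)\to\dots\to C_0(\widetilde X)\to\bbZ\to0.
\]
Schanuel's lemma shows that $\pi=\pi_d(X)$ is stably free of rank $r$. It is free by Corollary~\ref{cor:free}.

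The homotopy type of a $(G,d)$-complex is determined by $G$, the module $\pi$, and the Postnikov invariant $\kappa\in H^{d+1}(G;\pi)$, up to isomorphism \cite{MW,Dy}. If $d\ge h$, then $\kappa=0$ and we are done.

Let $d=h-1$. By Poincar\'e duality, $H^h(G;\pi)$ is the group of coinvariants $\pi_G\cong\bbZ^r$. Up to sign, $\kappa$ corresponds to the image of the fundamental class in the exact sequence
\[
0\to H_h(G;\bbZ)\to\pi_G\to H_d(X;\bbZ).
\]
The last group is torsion-free because $\dim X\le d$, so $\kappa$ is a primitive vector. The subgroup $\GL_r(\bbZ)$ of $\operatorname{Aut}(\pi)$ acts transitively on primitive vectors. Hence the pair $(\pi,\kappa)$ is determined by $r$ up to isomorphism.
\end{proof}

\begin{remark}
A unimodular row over a group ring, together with a relation $\sum a_iw_i=1$, involves only finitely many group elements. Theorem~\ref{thm:main} and parts (1) and (3) of Corollary~\ref{cor:free} therefore hold for all locally nilpotent groups. Our results say nothing about the classification of the non-free modules of rank one.
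\end{remark}

\end{document}
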